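\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal{T}}
\newcommand{\Tb}{\overline{\mathcal{T}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
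\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Weil--Petersson geodesics on moduli spaces of Klein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Weil--Petersson geodesic flow on moduli spaces of Klein surfaces, or equivalently of real algebraic curves. In contrast with the oriented case, we prove that almost every geodesic has finite length. On a non-orientable surface without boundary, it ends in both directions by pinching a single 1-sided curve. The places where geodesics end are walls of codimension one, and a geodesic can be continued either by reflecting it or by letting the real curve change its topological type. We prove that both continuations define mixing flows whenever the moduli space has dimension at least two. This extends the ergodicity theorem of Burns, Masur and Wilkinson from complex to real curves. In particular, almost every geodesic in the moduli space of real curves of genus $g\geq2$ visits every topological type, for a proportion of time given by its volume.
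\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This article has two purposes. We first determine the fate of a typical Weil--Petersson geodesic in the moduli space of a non-orientable or bordered hyperbolic surface. We then continue such geodesics beyond their endpoints and establish the ergodicity of the resulting flows. The first problem belongs to hyperbolic geometry, while the second has a natural reading in real algebraic geometry, where the continued geodesics connect real curves of different topological types.

\subsection{Motivation and background}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, let $\T$ be its Teichm\"uller space, and let $\Mod$ be its pure mapping class group. The Weil--Petersson metric on $\T$ is negatively curved but incomplete, since a geodesic can pinch a curve in finite time. This is nevertheless exceptional: Wolpert \cite{Wol03} showed that almost every geodesic is defined for all time. Burns, Masur and Wilkinson \cite{BMW12} then proved that the geodesic flow of $\T/\Mod$ is ergodic, and in fact Bernoulli. Both results rely on the thinness of the boundary, which has real codimension two.

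The moduli space of a non-orientable surface behaves differently, because of its 1-sided curves. Danthony and Nogueira \cite{DN90} proved that almost every measured foliation has a closed 1-sided leaf, and Norbury \cite{Nor08} found that his analogue of the symplectic volume diverges when a 1-sided geodesic becomes short. Gendulphe \cite{Gen17} proved that the Teichm\"uller flow has infinite volume and is not ergodic. He proposed comparing the moduli space with a geometrically finite hyperbolic orbifold of infinite volume, in which the locus where a given 1-sided curve has a fixed small length plays the role of a hyperplane, or of a hypersurface equidistant from one. Khan \cite{Kha24} developed a Patterson--Sullivan theory along these lines, for the region where no 1-sided curve is short. For the Weil--Petersson metric, a combinatorial model has recently been studied in \cite{SSS26}. As far as we know, however, the following basic questions have remained open:
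\begin{itemize}
\item[\textbf{Q1:}] Is a typical Weil--Petersson geodesic in the moduli space of a Klein surface defined for all time? If not, how does it end?
\item[\textbf{Q2:}] Does the ergodicity theorem of \cite{BMW12} have a counterpart for Klein surfaces and real algebraic curves?
\end{itemize}
We answer both questions for every topological type.

\subsection{Main results and future directions}

We assume throughout that $d:=3g-3+n\geq2$. A \emph{real structure} $\sigma$ is the isotopy class of an orientation-reversing involution of $S$, which may permute the punctures. Its \emph{type} is its conjugacy class under $\Mod$. The fixed set $\T_\sigma\subset\T$ is the Teichm\"uller space of the Klein surface $S/\sigma$, with boundary lengths allowed to vary. It is totally geodesic and has real dimension $d$. Its quotient $\M_\sigma$ by the centraliser of $\sigma$ in $\Mod$ is the moduli space of real curves of type $\sigma$. We always use the Riemannian volume of the Weil--Petersson metric and the associated Liouville measure. This volume is finite on $\M_\sigma$, unlike Norbury's.

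A curve $\alpha$ is \emph{real} if $\sigma\alpha=\alpha$. Pinching one real curve produces a \emph{wall}, that is, a boundary face of codimension one. We write $\partial\M_\sigma$ for the union of the walls in the moduli space. Our first main result answers \textbf{Q1}.

\begin{theorem}\label{thm:finite}
For almost every unit tangent vector of $\T_\sigma$, the maximal Weil--Petersson geodesic through it has finite length. At each of its two ends exactly one curve is pinched, this curve is real, and the geodesic meets its wall transversally. The mean length of these geodesics, with respect to the Liouville flux through the walls, is
\begin{equation}\label{eq:mean}
\frac{d\,\omega_d}{\omega_{d-1}}\cdot\frac{\vol(\M_\sigma)}{\area(\partial\M_\sigma)}\in(0,\infty),
\end{equation}
where $\omega_j$ is the volume of the unit ball of $\R^j$.
\end{theorem}

When $S$ is the orientation cover of a non-orientable surface $N$ without boundary, the real curves are the lifts of the 1-sided curves of $N$. Thus almost every geodesic in the Teichm\"uller space of $N$ runs, in finite time, from the pinching of a 1-sided curve to the pinching of a 1-sided curve.

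There are two natural ways of continuing a geodesic which reaches the wall of $\alpha$. One may reflect it back into $\T_\sigma$, as in a billiard. Alternatively, the node $zw=t$ can be smoothed with either sign of the real parameter $t$, and one may let $t$ change sign. The geodesic then enters $\T_{D_\alpha\sigma}$, where $D_\alpha$ is the Dehn twist, and the type of the real curve may change. We call the resulting flows the \emph{reflected flow} and the \emph{transmitted flow}. Two types are \emph{connected} if they are related by a sequence of moves $\sigma\mapsto D_\alpha\sigma$ with $\alpha$ real. Our second main result answers \textbf{Q2}.

\begin{theorem}\label{thm:mixing}
Let $\sigma$ be any real structure. Each of the following flows is defined for all time almost everywhere, preserves the finite Liouville measure, and is mixing:
\begin{enumerate}
\item the reflected flow on the unit tangent bundle of $\M_\sigma$;
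\item the transmitted flow on the unit tangent bundle of $\bigsqcup_{\sigma'}\M_{\sigma'}$, where $\sigma'$ runs over the types connected to $\sigma$.
\end{enumerate}
If $n=0$, the union in \textup{(2)} is the moduli space of all smooth real curves of genus $g$. Almost every transmitted geodesic then visits each of the $\lfloor(3g+4)/2\rfloor$ types, for an asymptotic proportion of time proportional to $\vol(\M_{\sigma'})$.
\end{theorem}

We deduce Theorem~\ref{thm:finite} from Theorem~\ref{thm:mixing}. The criterion of \cite{BMW12} cannot be applied to $\M_\sigma$, since it requires the $s$-neighbourhood of the boundary to have volume $o(s^2)$. We therefore remove the walls by unfolding, in the manner of Davis's reflection construction \cite{Dav08} and of Yamada's Teichm\"uller--Coxeter complex \cite{Yam10}. The unfolding of $\T$ considered by Yamada is singular along every wall. We show that the unfolding of the real locus is instead a Riemannian manifold of class $C^2$ there, with totally geodesic walls. This also gives a precise Weil--Petersson meaning to Gendulphe's hyperplanes. Full asymptotic expansions of the metric were obtained in \cite{MS15,MZ16}, but they allow logarithmic terms, and we argue directly from estimates of Wolpert and McMullen.

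The regularity we obtain does not put us in the smooth setting of \cite{BMW12}. We replace the Pesin theory used there by a Hopf argument on long finite segments, which allows the derivative of the curvature to be uncontrolled during short intervals of time.

\subsubsection*{Future direction 1: finer statistics}
We do not prove the Bernoulli property, nor any rate of mixing. It would be interesting to find the decay of the probability that a geodesic survives for time $t$ in Theorem~\ref{thm:finite}.

\subsubsection*{Future direction 2: the volumes}
Both theorems give a dynamical meaning to the Riemannian volumes of the spaces $\M_\sigma$ and of their walls. We know of no analogue of Mirzakhani's recursion for these numbers.

\subsection*{Organisation}
Section~\ref{sec:background} states the results on Weil--Petersson geometry that we use, and derives curvature and volume bounds on the real locus. Section~\ref{sec:unfolding} constructs the unfolded space and the two flows. Section~\ref{sec:hopf}, which involves no Teichm\"uller theory, contains the geometric part of the Hopf argument. The main theorems are proved in Section~\ref{sec:proofs}. Appendix~\ref{sec:appendix} supplies the derivative estimates needed at the walls.

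\section{Weil--Petersson geometry of Klein surfaces}\label{sec:background}

By a \emph{curve} we mean the isotopy class of an unoriented simple closed curve of $S$ which is essential and non-peripheral. We write $\ell_\alpha$ for its length function and set $\rho_\alpha:=(2\pi\ell_\alpha)^{1/2}$. The complex structure of $\T$ is denoted by $J$ and the curvature tensor by $R$.

\subsection{The completion and its estimates}

The following is due to Masur, Tromba, Wolpert, Daskalopoulos--Wentworth and Yamada; see \cite{Mas76,DW03,Wol03,Yam04} and the survey \cite[Section 2]{WolU}.

\begin{theorem}\label{thm:completion}
The Weil--Petersson metric is K\"ahler, with negative sectional curvature. Its completion $\Tb$ is a ${\rm CAT}(0)$ space. It is the union of strata $\T(\tau)$, where $\tau$ is a possibly empty set of disjoint curves and $\T(\tau)$ is the Teichm\"uller space of surfaces on which exactly $\tau$ is pinched. Near $\T(\tau)$, its topology is given by the Fenchel--Nielsen coordinates of a pants decomposition containing $\tau$, where $\ell_\alpha=0$ is allowed for $\alpha\in\tau$ and the twist angle $\theta_\alpha$ is then forgotten. The interior of a geodesic from $\T(\tau)$ to $\T(\tau')$ lies in $\T(\tau\cap\tau')$.
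\end{theorem}

In particular, a small ball about a point of $\T(\tau)$ meets only strata $\T(\tau')$ with $\tau'\subset\tau$. The set $\{\ell_\alpha=0\}$ is the fixed set of $D_\alpha$ in $\Tb$.

\begin{theorem}[Wolpert]\label{thm:wolpert}
The following hold, with constants that are uniform when the curves involved have bounded length.
\begin{enumerate}
\item[(W1)] If $\alpha,\alpha'$ are equal or disjoint, then $\langle\grad\rho_\alpha,\grad\rho_{\alpha'}\rangle=\delta_{\alpha\alpha'}+O(\rho_\alpha^3\rho_{\alpha'}^3)$. If $\beta,\beta'$ are disjoint from $\tau$, then $\langle\grad\ell_\beta,\grad\ell_{\beta'}\rangle$ extends continuously to a neighbourhood of $\T(\tau)$ in $\Tb$, and on $\T(\tau)$ it is the pairing of that stratum.
\item[(W2)] $\Hess\rho_\alpha=3\rho_\alpha^{-1}(d\rho_\alpha\circ J)^2+O(\rho_\alpha^3)$.
\item[(W3)] Where the curves $\alpha$ of a pants decomposition have bounded length,
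\[R=\sum_\alpha c_\alpha\,\eta_\alpha\otimes\eta_\alpha+O(1),\qquad \eta_\alpha:=d\rho_\alpha\wedge(d\rho_\alpha\circ J),\quad c_\alpha=O(\rho_\alpha^{-2}).\]
\item[(W4)] The Alexandrov tangent cone of $\Tb$ at $p\in\T(\tau)$ is isometric to $\R_{\geq0}^{\tau}\times T_p\T(\tau)$. The first coordinates of a geodesic issuing from $p$ are the initial derivatives of the $\rho_\alpha$, $\alpha\in\tau$. If such a derivative vanishes, then $\rho_\alpha$ vanishes along the whole geodesic.
\end{enumerate}
\end{theorem}

Items (W1), (W2) and (W4) are proved in \cite{Wol08}; see \cite[Theorem 10, Corollary 11, Theorem 13]{WolU} and \cite[Theorem 4.18]{Wol08}. Item (W3) restates the main theorem of \cite{Wol12}; see also \cite[Theorem 15]{WolU}. That theorem says that, in the complex frame $\grad\rho_\alpha$, all components of $R$ are bounded except the diagonal ones, which are $O(\rho_\alpha^{-2})$. The frame is uniformly non-degenerate \cite[Corollary 4.4]{Wol08}. By (W1), the dual frame differs from the complex-linear extension of $d\rho_\alpha$ by $O(\rho_\alpha^3)$, which gives the form above.

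Higher derivatives are controlled by the Teichm\"uller norm $\|\cdot\|_T$, as in \cite[Section 5]{BMW12}.

\begin{theorem}[McMullen \cite{McM00}]\label{thm:mcmullen}\leavevmode
\begin{enumerate}
\item[(M1)] For every sufficiently small $\epsilon>0$, we have $\|v\|_T^2\asymp\|v\|^2+\sum_{\ell_\gamma<\epsilon}|\partial\log\ell_\gamma(v)|^2$.
\item[(M2)] Consider the Bers embedding centred at $p\in\T$, with the supremum norm. At the origin, this norm is uniformly comparable to $\|\cdot\|_T$. The derivatives there of any given order of the Weil--Petersson metric tensor, and of any given positive order of $\log\ell_\gamma$, are bounded independently of $p$ and $\gamma$.
\end{enumerate}
\end{theorem}

Item (M1) is \cite[Theorem 1.7]{McM00}. Item (M2) is the Cauchy estimate of \cite[Section 8]{McM00}. Indeed, the Bers image lies between the balls of radii $\frac12$ and $\frac32$, the K\"ahler form has a primitive with a bounded holomorphic extension to quasifuchsian space, and $\ell_\gamma$ has a holomorphic extension with positive real part. By (M1) and (W1), the inverse of the metric tensor in this chart is $O(1/\sys)$, where $\sys$ is the systole. One thus obtains the bound of \cite{BMW12}
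\begin{equation}\label{eq:nablaR}
\|\nabla R\|\leq C\sys^{-N_0}\qquad\text{for some }N_0>0.
\end{equation}

\subsection{The real locus}

A real structure $\sigma$ acts on $\T$ as an antiholomorphic isometric involution. Hence $\T_\sigma$ is convex, totally geodesic and Lagrangian. By Theorem~\ref{thm:completion}, its closure $\Tb_\sigma$ is the fixed set of $\sigma$ in $\Tb$. There are finitely many types.

If $\alpha$ is real, then $\grad\rho_\alpha$ is tangent to $\T_\sigma$, so that
\begin{equation}\label{eq:notwist}
d\rho_\alpha\circ J=0\quad\text{on }\T_\sigma.
\end{equation}
Thus the singular terms in (W2) and (W3) disappear for real curves. Moreover $\sigma D_\alpha\sigma^{-1}=D_\alpha^{-1}$. It follows that $D_\alpha^{\pm1}\sigma$ are two real structures, conjugate under $D_\alpha$, whose fixed sets meet $\{\ell_\alpha=0\}$ in the same set as $\Tb_\sigma$. The twist angles $\theta_\alpha$ on $\T_\sigma$ and on $\T_{D_\alpha\sigma}$ differ by $\pi$, which is the change of sign of $t$ described in the introduction.

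We measure the degeneration of a point of $\Tb_\sigma$ by two functions:
\[\delta_0:=\min\Big(1,\min_\alpha\ell_\alpha^{1/2}\Big),\qquad\delta_1:=\min\Big(1,\min_{\sigma\alpha\neq\alpha}\ell_\alpha^{1/2}\Big).\]
They are Lipschitz by (W1). The first vanishes on the whole boundary, and the second only where a pair of conjugate curves is pinched.

\begin{lemma}\label{lem:bounds}
There are constants $C$ and $N\geq1$ such that $\|R\|\leq C\delta_1^{-2}$ and $\|\nabla R\|\leq C\delta_0^{-N}$ on $\T_\sigma$. The volume of $\M_\sigma$ and the area of $\partial\M_\sigma$ are finite, and in $\M_\sigma$ we have
\[\vol\{\delta_0<s\}=O(s),\qquad\vol\{\delta_1<s\}=O(s^4).\]
\end{lemma}

\begin{proof}
Since $\T_\sigma$ is totally geodesic, $R$ and $\nabla R$ are the restrictions of the ambient tensors. Every surface has a pants decomposition of bounded length, so the first two bounds follow from (W3), \eqref{eq:notwist} and \eqref{eq:nablaR}.

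Cover the Deligne--Mumford compactification by finitely many small Kuranishi charts. In a sufficiently small chart, an antiholomorphic involution of a fibre comes from one of the central fibre. Hence $\M_\sigma$ is covered by the fixed sets of finitely many antiholomorphic involutions of these charts. For each of them, averaging gives holomorphic coordinates $(t_j,s_i)$ such that $t_j=0$ is the locus where the $j$-th node persists, and such that the involution conjugates every coordinate and permutes the $t_j$ as it permutes the nodes. Put $r_j=|\log|t_j||^{-1/2}$ and $\vartheta_j=\arg t_j$. Then $r_j^2$ is comparable to the length of the corresponding curve, and by Masur's estimate \cite{Mas76,Wol03} the metric is comparable to
\[\sum_j\big(dr_j^2+r_j^6\,d\vartheta_j^2\big)+\sum_i|ds_i|^2.\]
On the fixed set, a real node has $\vartheta_j\in\{0,\pi\}$ and contributes a factor $dr_j$ to the volume form. A pair of conjugate nodes contributes a single factor $r_j^3\,dr_j\,d\vartheta_j$. The remaining assertions follow by integration.
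\end{proof}

\section{Unfolding along the walls}\label{sec:unfolding}

We treat the two flows together by fixing $e\in\{0,1\}$ and gluing $\Tb_\sigma$ to $\Tb_{D_\alpha^e\sigma}$ along the wall of $\alpha$. The value $e=0$ gives the reflected flow, and $e=1$ the transmitted flow. We call these closed pieces \emph{chambers}.

\subsection{The metric across a wall}

Let $p\in\Tb_\sigma\cap\T(\tau)$, and suppose that every curve of $\tau$ is real. Put $k=|\tau|$. The involution $\sigma$ acts antiholomorphically on $\T(\tau)$, and the lengths of the curves disjoint from $\tau$ have differentials spanning $T_p^*\T(\tau)$. We can therefore choose local coordinates on $\T(\tau)$ at $p$ consisting of $d-k$ functions $x_i$ of the form $\ell_\beta+\ell_{\sigma\beta}$ and $d-k$ functions $z_i$ of the form $\ell_\beta-\ell_{\sigma\beta}$. These functions are also defined near $p$ in $\Tb$.

\begin{lemma}\label{lem:box}
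The map $(\rho,x)=((\rho_\alpha)_{\alpha\in\tau},(x_i))$ is a homeomorphism from a neighbourhood of $p$ in $\Tb_\sigma$ onto a box $[0,r)^k\times V$, with $V\subset\R^{d-k}$ open. It is a diffeomorphism on the interior.
\end{lemma}

\begin{proof}
Use Fenchel--Nielsen coordinates for a pants decomposition containing $\tau$. The functions $x,z$ do not depend on the angles $\theta_\alpha$, $\alpha\in\tau$, and they are analytic in the other coordinates up to $\ell_\alpha=0$. By the inverse function theorem, $(\rho,x,z)$ identifies a neighbourhood of $p$, modulo twisting along $\tau$, with a box. On this box $\sigma$ acts by $z\mapsto-z$. Since $\sigma$ reverses each twist flow, it acts on the fibre over a point $(\rho,x,0)$ by $\theta_\alpha\mapsto h_\alpha(\rho,x)-\theta_\alpha$, for those $\alpha$ with $\rho_\alpha>0$. Here $h_\alpha$ is continuous where it is defined, and smooth in the interior. Each such fibre thus contains exactly one fixed point, namely $\theta_\alpha=h_\alpha/2$.
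\end{proof}

For $\varepsilon\in\{0,1\}^\tau$, write $D^{e\varepsilon}=\prod_\alpha D_\alpha^{e\varepsilon_\alpha}$. The same functions $(\rho,x)$ serve as coordinates on each of the $2^k$ chambers $\Tb_{D^{e\varepsilon}\sigma}$. Glue the chambers whose labels differ only in $\varepsilon_\alpha$ along $\{\rho_\alpha=0\}$, and use the signed coordinates $\tilde\rho_\alpha=(-1)^{\varepsilon_\alpha}\rho_\alpha$.

\begin{proposition}\label{prop:C2}
In the coordinates $(\tilde\rho,x)$, the Weil--Petersson metrics of the chambers form a Riemannian metric of class $C^2$ near $p$. It has non-positive sectional curvature, and the walls $\{\tilde\rho_\alpha=0\}$ are totally geodesic.
\end{proposition}

\begin{proof}
Let $G^{ab}$ be the pairings of the gradients of the coordinates $(\rho,x)$. We use Greek indices for $\rho$, the indices $i,j$ for $x$, and $a,b,c$ for either. The coordinates are invariant under the real structure of each chamber, so their gradients can be computed in $\T$. By (W1),
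\begin{equation}\label{eq:G}
G^{\alpha\alpha'}=\delta_{\alpha\alpha'}+O(\rho_\alpha^3\rho_{\alpha'}^3),\qquad G^{\alpha i}=O(\rho_\alpha^3),
\end{equation}
and $(G^{ab})$ is continuous up to the boundary and positive definite near $p$. Lemma~\ref{lem:derivatives} shows that, in each chamber, the derivatives of $G^{ab}$ of order at most two extend continuously to the boundary, and that those involving $\partial/\partial\rho_\alpha$ vanish on $\{\rho_\alpha=0\}$.

Compare the signed coefficients on the two sides of $\{\tilde\rho_\alpha=0\}$. If exactly one index equals $\alpha$, both vanish on the wall by \eqref{eq:G}. Otherwise they carry the same sign, and by (W1) they are the value of one continuous function at one point of $\Tb$. So the coefficients agree on the wall, and hence so do their tangential derivatives. The other derivatives of order at most two vanish on both sides. The glued metric is therefore $C^2$. Its curvature is non-positive by continuity. Finally, (W2) and \eqref{eq:notwist} show that $\Hess\tilde\rho_\alpha$ vanishes on $\{\tilde\rho_\alpha=0\}$.
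\end{proof}

\subsection{The unfolded space}

Let $W$ be the right-angled Coxeter group with one generator $s_\alpha$ for each curve, in which two distinct generators commute exactly when the curves are disjoint. For a reduced word $w=s_{\alpha_1}\cdots s_{\alpha_j}$, put
\[\sigma_w:=D_{\alpha_j}^e\cdots D_{\alpha_1}^e\,\sigma.\]
Call $w$ \emph{admissible} if each $\alpha_i$ is fixed by the element associated with the preceding prefix. In this case $\sigma_w$ is a real structure.

Two reduced words for one element differ by commutations \cite[Theorem 3.4.2]{Dav08}. If $\alpha$ and $\beta$ are disjoint, then $D_\alpha$ commutes with $D_\beta$ and fixes $\beta$. Hence $\sigma_w$ and admissibility depend only on the element $w\in W$. If $w$ is admissible and $\alpha$ is real for $\sigma_w$, then $ws_\alpha$ is admissible and $\sigma_{ws_\alpha}=D_\alpha^{\pm e}\sigma_w$, where the sign records whether the word length goes up or down.

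\begin{definition}
Let $\Y$ be the length space obtained from $\bigsqcup_{w\text{ admissible}}\{w\}\times\Tb_{\sigma_w}$ by identifying $(w,q)$ with $(ws_\alpha,q)$ whenever $\alpha$ is real for $\sigma_w$ and $\ell_\alpha(q)=0$. The \emph{unfolded space} $\X$ is the universal cover of $\Y$.
\end{definition}

A curve of finite length on the wall of $\alpha$ is fixed by $D_\alpha$. Thus $\delta_0$ and $\delta_1$ are well-defined Lipschitz functions on $\Y$ and on $\X$. We set
\[\Sigma:=\{\delta_1=0\}\subset\X,\qquad M:=\X\setminus\Sigma,\qquad M^\circ:=\{\delta_0>0\}\subset M.\]

\begin{proposition}\label{prop:cat0}
The space $\X$ is complete and ${\rm CAT}(0)$. Its open subset $M$ is convex, and is a Riemannian manifold of dimension $d$ with a metric of class $C^2$.
\end{proposition}

\begin{proof}
Consider a point $(w,p)\in\Y$ with $p\in\T(\tau)$. Let $\tau_\R\subset\tau$ consist of the real curves, and choose $w$ shortest in its coset under $\langle s_\alpha:\alpha\in\tau_\R\rangle$. The chambers containing the point are labelled by $\varepsilon\in\{0,1\}^{\tau_\R}$, and their real structures are $D^{e\varepsilon}\sigma_w$.

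Glue copies of the whole of $\Tb$ in the same pattern, and call the result $\mathcal D$. It is obtained from $\Tb$ by doubling successively along the sets $\{\ell_\alpha=0\}$, $\alpha\in\tau_\R$. At each step this set is the fixed set of the isometry $D_\alpha$, so it is closed and convex. Hence $\mathcal D$ is complete and ${\rm CAT}(0)$ by the gluing theorem \cite[Theorem II.11.1]{BH99}, and each copy of $\Tb$ is convex in it. The map
\[(\varepsilon,q)\longmapsto(\varepsilon,D^{e\varepsilon}\sigma_w\,q)\]
is a well-defined isometry of $\mathcal D$, so its fixed set is convex. Only curves of $\tau$ are pinched near $p$. Therefore a small ball about $(w,p)$ in $\Y$ is a ball in this fixed set, and $\Y$ is locally ${\rm CAT}(0)$.

The projection $\Y\to\Tb$ is $1$-Lipschitz. The projection of a Cauchy sequence thus converges, say to a point of $\T(\tau)$. Short paths between late terms can cross only walls of curves in $\tau$, whose generators span a finite group. So the tail of the sequence lies in finitely many chambers, and it converges. Hence $\Y$ is complete. By the Cartan--Hadamard theorem \cite[Theorem II.4.1]{BH99}, $\X$ is complete and ${\rm CAT}(0)$.

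Near a point of $M$ we have $\tau=\tau_\R$, and Proposition~\ref{prop:C2} provides a chart with a $C^2$ metric. Its length metric is locally that of $\X$, since each chamber is the completion of its interior. The transition maps are local isometries, and hence are $C^3$ \cite{CH70}.

It remains to prove convexity, for which we use the first variation argument of \cite{Wol08}. Suppose that a geodesic has an interior point $(w,p)\in\Sigma$, and let $\beta\in\tau\setminus\tau_\R$. Near this point it is a geodesic of $\mathcal D$. Its two halves lie in chambers $\varepsilon^\pm$, and project to geodesics $c_\pm$ of $\Tb$ from $p$ to points $q_\pm$. Let $A\subset\Tb$ be the set where $\ell_\alpha=0$ for all $\alpha$ with $\varepsilon^+_\alpha\neq\varepsilon^-_\alpha$. A path from $q_-$ to $q_+$ through $A$ lifts to a competing path in $\mathcal D$. Thus $p$ minimises $\dist(q_-,\cdot)+\dist(\cdot,q_+)$ on $A$.

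By (W4), there is a geodesic $c$ from $p$ whose direction is the coordinate axis of $\beta$, and it lies in $A$. The first variation formula \cite[Corollary II.3.6]{BH99} gives
\[\cos\angle(c,c_+)+\cos\angle(c,c_-)\leq0.\]
The two cosines are the initial derivatives of $\rho_\beta$ along $c_\pm$, which are non-negative. So both vanish, and $\rho_\beta$ vanishes on both halves by (W4). The set of interior times spent in $\Sigma$ is therefore open as well as closed. A geodesic with endpoints in $M$ consequently avoids $\Sigma$.
\end{proof}

\subsection{The two flows}

Let $\PP$ be the phase space of Theorem~\ref{thm:mixing}, that is, the set of pairs $(\sigma',v)$ modulo $\Mod$, where $\sigma'$ has the type of some $\sigma_w$ and $v$ is a unit tangent vector of $\T_{\sigma'}$. Its Liouville measure $m$ is finite by Lemma~\ref{lem:bounds}. We denote the Liouville measure of $T^1M$ by $\mu$. The natural surjection $T^1M^\circ\to\PP$ locally preserves measure, away from the null set of orbifold points.

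The geodesics of $M$ which lie in a wall, or meet the intersection of two walls, form a null set. Every other geodesic crosses walls transversally, and at isolated times. When it reaches $\{\rho_\alpha=0\}$ from $\T_{\sigma'}$ with velocity $(\dot\rho_\alpha,\dot x)$, it leaves into $\T_{D_\alpha^{\pm e}\sigma'}$ with velocity $(-\dot\rho_\alpha,\dot x)$. The two signs give the same trajectory modulo $D_\alpha$. Hence the geodesic flow of $M$ descends to a partially defined flow $\varphi_t$ on $\PP$, and this is our definition of the reflected and transmitted flows. Each $\varphi_t$ is injective by time reversal, and so preserves $m$ where it is defined. We use the same symbol for the flow on $T^1M$, and write $\gamma_v$ for the geodesic with initial velocity $v$.

\begin{lemma}\label{lem:complete}
The set of $v\in\PP$ for which $\delta_1(\gamma_v(t))<s$ at some time $t\in[0,1]$ has measure $O(s^3)$. In particular, almost every geodesic of $M$ is defined for all time.
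\end{lemma}

\begin{proof}
Since $\delta_1$ is Lipschitz, such a geodesic either starts in $\{\delta_1<2s\}$, or spends time at least $cs$ there during $[0,1]$. By invariance of $m$ and Lemma~\ref{lem:bounds}, these vectors have measure $O(s^4)+O(s^4/s)$. A geodesic which stops in finite time converges to a point of $\Sigma$, so $\delta_1\to0$ along it. Letting $s\to0$ and iterating proves the last assertion.
\end{proof}

\section{A Hopf argument for tame geodesics}\label{sec:hopf}

In this section, $M$ is any Riemannian manifold of dimension $d\geq2$, with a $C^2$ metric, which is ${\rm CAT}(0)$ for its distance. It need not be complete. Each exponential map is then a $C^1$ diffeomorphism from its domain onto $M$, and geodesic segments depend continuously on their endpoints. In particular, the union of the segments joining two compact sets is compact.

Let $S_x$ be the unit sphere at $x$. Define $\Theta(x,y)$ by $dy=\Theta(x,y)\,dL\,dv$, where $y=\exp_x(Lv)$ and $v\in S_x$. Let $U_y(p)$ be the shape operator at $p$ of the sphere centred at $y$, which is positive definite. Along a geodesic from $y$, the logarithmic derivative of $\Theta(y,\cdot)$ is $\tr U_y$. The Wronskian of the two Jacobi tensors vanishing at $y$ and at $y'$ is constant along $[y,y']$. Evaluating it at the endpoints and at an interior point $p$ shows that $\Theta$ is symmetric, and that
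\begin{equation}\label{eq:wronskian}
\Theta(y,y')=\Theta(p,y)\,\Theta(p,y')\,\det\big(U_y(p)+U_{y'}(p)\big).
\end{equation}

\begin{definition}\label{def:tame}
A unit vector $v$ is \emph{tame} if $\gamma=\gamma_v$ is defined on $[0,\infty)$ and satisfies the following conditions.
\begin{enumerate}
\item[(T1)] There are $r\in(0,1)$, $\kappa>0$ and a set of integers $k$ of positive lower density for which $\bar B(\gamma(k),2r)$ is compact and has sectional curvature at most $-\kappa$.
\item[(T2)] For every $b>0$ and all large $t$, we have $\|R\|\leq e^{bt}$ on $B(\gamma(t),e^{-bt})$.
\item[(T3)] For every $b>0$ there is $b'>0$ with the following property. For all large $k$, and all $t\in[k,k+1]$ outside a set of measure at most $e^{-b'k}$, the tensor $R$ is $C^1$ and satisfies $\|\nabla R\|\leq e^{bt}$ on $B(\gamma(t),e^{-bt})$.
\end{enumerate}
\end{definition}

For the rest of the section we fix $x\in M$ and $r_0\in(0,\frac12]$ such that $B_0:=\bar B(x,r_0)$ is compact and has negative sectional curvature.

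\subsection{Contraction and distortion}

The next lemma is a finite-time version of the distortion estimate behind Anosov's absolute continuity theorem; see \cite{Bri95} for the compact case.

\begin{lemma}\label{lem:distortion}
Let $v\in S_x$ be tame. There are $C,a>0$ such that the following holds for all $L\geq C$ and $p\in B_0$, with $y=\gamma_v(L)$. For $t\in[1,L]$, the point of $[p,y]$ at distance $L-t$ from $y$ lies within $Ce^{-at}$ of $\gamma_v(t)$. Moreover,
\[\Theta(p,y)\leq C\,\Theta(x,y),\qquad\|U_y(p)\|\leq C.\]
\end{lemma}

\begin{proof}
All constants below are independent of $L$ and $p$. Write $\gamma=\gamma_v$, and let $(p_s)_{s\in[0,1]}$ be the segment from $x$ to $p$. For $t\in[1,L]$, let $c_s(t)$ be the point of $[p_s,y]$ at distance $L-t$ from $y$, so that $c_0=\gamma$. Then $Y_s=\partial_sc_s$ is a perpendicular Jacobi field vanishing at $t=L$. Put
\[f(t):=\int_0^1|Y_s(t)|\,ds.\]

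\emph{Step 1: contraction.} The function $f$ is convex and vanishes at $L$, so it is non-increasing. Since $c_s(1)$ is the projection of $p_s$ to the convex ball $\bar B(y,L-1)$, we have $f\leq1$. Let $k$ be as in (T1), and let $t\in[k,k+r]$. The path $s\mapsto c_s(t)$ starts at $\gamma(t)$. A part of it of length at least $\min(f(t),r)\geq rf(t)$ thus lies in $\bar B(\gamma(k),2r)$, where $|Y_s|''\geq\kappa|Y_s|$. Hence $f''\geq\kappa rf$ on $[k,k+r]$, and
\[f(k)\geq\big(1+\tfrac12\kappa r^3\big)f(k+r)\qquad\text{if }k+r\leq L.\]
These integers have positive lower density, so $f(t)\leq Ce^{-at}$. This is the first assertion.

\emph{Step 2: comparison of curvatures.} Choose orthonormal frames $E_s$ at $y$, with first vector $\dot c_s(L)$, which rotate with speed $|Y_s'(L)|$. Transport $E_s$ in parallel along $c_s$. By convexity, $\int_0^1|Y_s'(L)|\,ds\leq f(L-1)$. The Ricci identity gives
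\[|\nabla_sE_s(t)|\leq C|Y_s'(L)|+C\int_t^L\|R\|\,|Y_s|\,dt'.\]
Apply (T3) with the parameter $a/4$ to obtain $b'$, and apply (T2) with $b=\min(a/4,b'/2)$. For $t$ beyond some $t_0$, the path $s\mapsto c_s(t)$ lies in the balls of both conditions, and
\[\int_0^1|\nabla_sE_s(t)|\,ds\leq Ce^{-(a-b)t}.\]
Let $K_s(t)$ be the matrix of $R(\cdot,\dot c_s)\dot c_s$ on $\dot c_s^\perp$ in the frame $E_s$. If $t\geq t_0$ is not exceptional for (T3), integration in $s$ gives
\[|K_1(t)-K_0(t)|\leq Ce^{at/4}e^{-at}+Ce^{bt}e^{-(a-b)t}\leq Ce^{-at/2}.\]
At exceptional times we only use $|K_1-K_0|\leq Ce^{bt}$. These times contribute $O(e^{-b'k/2})$ to the integral over $[k,k+1]$. Therefore, for some $a'>0$,
\begin{equation}\label{eq:K}
\int_t^L|K_1-K_0|\,dt'\leq Ce^{-a't}\qquad(t_0\leq t\leq L).
\end{equation}

\emph{Step 3: comparison of Jacobians.} Let $U_s$ be the matrix of $U_y$ along $c_s$, and put $Z=U_1-U_0$. In terms of the distance $q=L-t$ from $y$, the Riccati equation gives
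\[\frac{dZ}{dq}=-U_1Z-ZU_0-(K_1-K_0),\qquad Z\to0\text{ as }q\to0.\]
Since $U_0$ and $U_1$ are positive, the Hilbert--Schmidt norm satisfies $d|Z|/dq\leq|K_1-K_0|$. By \eqref{eq:K}, $|Z|\leq Ce^{-a't}$ for $t\geq t_0$. Integrating $\tr Z$, we obtain
\[\Theta(c_1(t_0),y)\leq C\,\Theta(\gamma(t_0),y)\leq C\,\Theta(x,y).\]

We may take $t_0$ to be an integer as in (T1), so large that $f(t_0)\leq r$. Then the segment from $c_1(t_0+r)$ to $p$ lies in the union of the segments joining $\bar B(\gamma(t_0),2r)$ to $B_0$. On this fixed compact set the curvature is at least $-\lambda^2$, for some $\lambda>0$. Riccati comparison gives $U_y\leq\lambda\coth(\lambda r)$ on $[c_1(t_0),p]$, a segment of length at most $t_0+1$. This bounds both $U_y(p)$ and $\Theta(p,y)/\Theta(c_1(t_0),y)$.
\end{proof}

\subsection{Joining two rays}

\begin{lemma}\label{lem:visibility}
For every $\epsilon\in(0,r_0]$ there is $\theta(\epsilon)>0$ such that $[y,y']$ meets $\bar B(x,\epsilon)$ whenever $\angle_x(y,y')>\pi-\theta(\epsilon)$.
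\end{lemma}

\begin{proof}
Let $Y$ be a perpendicular Jacobi field along a geodesic from $x$, with $Y(0)=0$ and $|Y'(0)|=1$. By negative curvature in $B_0$ and convexity of $|Y|$, there is $\eta=\eta(\epsilon)>0$ such that $|Y(h)|\geq(1+\eta)h$ for all $h\geq\epsilon$.

Suppose that $[y,y']$ avoids $\bar B(x,\epsilon)$. If it is radial, the angle at $x$ is zero. Otherwise parametrise it by arc length as $\exp_x(h\xi)$, with $\xi\in S_x$, and let $\phi\in(0,\pi)$ be its angle with the radial direction. We have $\dot h=\cos\phi$ and $\ddot h\geq\sin^2\phi/h$, so $-\dot\phi\geq\sin\phi/h$. It follows that
\[|\dot\xi|\leq\frac{\sin\phi}{(1+\eta)h}\leq\frac{-\dot\phi}{1+\eta}.\]
Hence $\angle_x(y,y')\leq\pi/(1+\eta)$.
\end{proof}

For $u,v\in S_x$ with complete geodesics, put
\[\Delta(u,v):=\lim_{L\to\infty}\Big(2L-\dist\big(\gamma_u(-L),\gamma_v(L)\big)\Big).\]
The expression is non-decreasing in $L$, and it is positive if $u\neq v$. By Lemma~\ref{lem:visibility} and the triangle inequality,
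\begin{equation}\label{eq:Delta}
0<\Delta(u,v)\leq2\epsilon\qquad\text{whenever }0<\angle(u,v)<\theta(\epsilon).
\end{equation}

The following proposition takes the place of the absolute continuity and the local product structure of the horospherical foliations.

\begin{proposition}\label{prop:product}
Suppose that almost every vector in $S_x$ is tame, and let $\mathcal N\subset T^1M$ be a null set. For almost every pair $(u,v)\in S_x^2$ with $\angle(u,v)<\theta(r_0)$, there are a complete geodesic $c$ and numbers $a_\pm$ such that:
\begin{enumerate}
\item $\dist(c(t+a_+),\gamma_v(t))\to0$ as $t\to+\infty$;
\item $\dist(c(t+a_-),\gamma_u(t))\to0$ as $t\to-\infty$;
\item $a_--a_+=\Delta(u,v)$;
\item $\dot c(t)\notin\mathcal N$ for almost every $t\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that $v$ and $-u$ are tame. Put $y=\gamma_u(-L_1)$ and $y'=\gamma_v(L_2)$. Let $c_{L_1,L_2}$ be the geodesic from $y$ to $y'$, parametrised so that $p=c_{L_1,L_2}(0)$ is its closest point to $x$. By Lemma~\ref{lem:visibility}, $p\in B_0$.

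Let $L_1,L_2\to\infty$. The vectors $\dot c_{L_1,L_2}(0)$ stay in a compact set. By Lemma~\ref{lem:distortion}, the two halves of the geodesic follow $\gamma_v$ and $\gamma_u$ exponentially closely, with time shifts at most $r_0$. They thus pass through the compact balls of (T1) at all large good times, so any bounded time interval is mapped into a fixed compact set. Every subsequential limit is therefore a complete geodesic $c$ satisfying (1) and (2). Given two such limits, the distance from one to the other is convex and tends to zero at both ends, so they coincide. Both have their closest point to $x$ at time zero. Hence $c_{L_1,L_2}\to c$. Property (3) follows from (1), (2) and the definition of $\Delta$.

To prove (4), let $E_C$ be the set of pairs under consideration for which the last two bounds of Lemma~\ref{lem:distortion} hold with the constant $C$, for both $v$ and $-u$ and all $L\geq C$. These sets exhaust almost all pairs as $C\to\infty$. On $E_C$, for large $L_1,L_2$, equation \eqref{eq:wronskian} gives
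\[\Theta(y,y')\leq C'\,\Theta(x,y)\,\Theta(x,y').\]
In polar coordinates at $x$, this says that
\begin{equation}\label{eq:density}
du\,dv\,dL_1\,dL_2=\frac{dy\,dy'}{\Theta(x,y)\Theta(x,y')}\leq C'\,\frac{dy\,dy'}{\Theta(y,y')}.
\end{equation}
On the other hand, let $w$ be the tangent vector of $[y,y']$ at the point with distances $t$ and $t'$ from $y$ and $y'$. Polar coordinates at $y$ and invariance of the Liouville measure give
\begin{equation}\label{eq:liouville}
\frac{dy\,dy'\,dt}{\Theta(y,y')}=d\mu(w)\,dt\,dt'.
\end{equation}
If $L_1,L_2\in[L,L+1]$ and $w=\dot c_{L_1,L_2}(s)$ with $s\in[0,1]$, then $t,t'\in[L-2,L+3]$. For every continuous, compactly supported $F\geq0$ on $T^1M$, equations \eqref{eq:density} and \eqref{eq:liouville} thus give
\[\int_{E_C}\int_{[L,L+1]^2}\int_0^1F\big(\dot c_{L_1,L_2}(s)\big)\,ds\,dL_1\,dL_2\,du\,dv\leq25\,C'\int F\,d\mu.\]
Let $L\to\infty$. By Fatou's lemma, the image of $du\,dv\,ds$ on $E_C\times[0,1]$ under $(u,v,s)\mapsto\dot c(s)$ is at most $25C'\mu$. Applying this to the null set $\bigcup_{j\in\Z}\varphi_j\mathcal N$ proves (4).
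\end{proof}

\section{Mixing and finite length}\label{sec:proofs}

We return to the manifold $M$ of Proposition~\ref{prop:cat0}, for either value of $e$. Every point $x\in M^\circ$ is the centre of a compact ball of negative curvature, so the results of Section~\ref{sec:hopf} apply to it.

\subsection{Mixing of the two flows}

\begin{lemma}\label{lem:tame}
Almost every vector of $T^1M$ is tame.
\end{lemma}

\begin{proof}
It is enough to argue on $\PP$, where the measure is finite. Exhaust $\PP$ by compact sets. By the ergodic theorem for $\varphi_1$, almost every vector of one of these sets returns to it with positive frequency. This gives (T1).

By Lemma~\ref{lem:complete} and the Borel--Cantelli lemma, almost every geodesic satisfies $\delta_1(\gamma(t))\geq1/t$ for all large $t$. Since $\delta_1$ is Lipschitz, it is then at least $1/(2t)$ on $B(\gamma(t),e^{-bt})$ for large $t$. The bound $\|R\|\leq C\delta_1^{-2}$ of Lemma~\ref{lem:bounds} extends to the walls by continuity, and gives (T2).

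For (T3) it suffices to treat rational $b$. Put $b_1=b/(2N)$. By Lemma~\ref{lem:bounds}, the measure of
\[\{t\in[k,k+1]:\delta_0(\gamma_v(t))<e^{-b_1k}\}\]
has integral $O(e^{-b_1k})$ over $v\in\PP$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $v$ it is at most $e^{-b_1k/2}$ for all large $k$. At the remaining times, $\delta_0\geq\frac12e^{-b_1k}$ on $B(\gamma_v(t),e^{-bt})$. This ball then lies in $M^\circ$, and on it $\|\nabla R\|\leq Ce^{bk/2}\leq e^{bt}$ for large $k$.
\end{proof}

Let $I^+$ be the space of $\psi\in L^2(\PP)$ whose lift to $T^1M$, also denoted by $\psi$, has the following property on some set of full measure: $\psi(v)=\psi(w)$ whenever $\dist(\gamma_v(t),\gamma_w(t))\to0$ as $t\to+\infty$. Define $I^-$ in the same way with $t\to-\infty$. These subspaces are invariant under the flow. They are closed, because a sequence converging in $L^2$ has a subsequence converging almost everywhere.

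We now follow the approach to mixing of Babillot \cite{Bab02} and Coud\`ene \cite{Cou07}. The next lemma is due to them, and we recall its proof since our flow is only defined almost everywhere.

\begin{lemma}\label{lem:weak}
For $f\in L^2(\PP)$, every weak limit point of $f\circ\varphi_t$ as $t\to+\infty$ lies in $I^+\cap I^-$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is continuous with compact support. If $\dist(\gamma_v(t),\gamma_w(t))\to0$, then $f(\varphi_tv)-f(\varphi_tw)\to0$. Indeed, over a compact part of a moduli space, geodesics which remain close for a definite time have close tangent vectors. By the Banach--Saks theorem, a weak limit point is an almost everywhere limit of Ces\`aro means of functions $f\circ\varphi_{t_j}$ with $t_j\to+\infty$. It therefore lies in $I^+$. By density this holds for all $f\in L^2$. Likewise, weak limit points as $t\to-\infty$ lie in $I^-$.

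Now write $f=f_1+f_2$, with $f_1\in I^-$ and $f_2\perp I^-$. We have $f_1\circ\varphi_t\in I^-$ for all $t$. For any $h\in L^2$, we have $\langle f_2\circ\varphi_t,h\rangle=\langle f_2,h\circ\varphi_{-t}\rangle\to0$ as $t\to+\infty$. So the weak limit points of $f\circ\varphi_t$ also lie in $I^-$.
\end{proof}

\begin{proposition}\label{prop:constant}
Every $\psi\in I^+\cap I^-$ is constant almost everywhere.
\end{proposition}

\begin{proof}
Let $\mathcal N\subset T^1M$ be a null set outside which both invariance properties hold, and put $\Psi_v(t):=\psi(\varphi_tv)$. By Lemma~\ref{lem:tame} and Fubini's theorem, almost every $x\in M^\circ$ has the following property. For almost every $v\in S_x$, the vectors $\pm v$ are tame, $\Psi_v$ is locally integrable, and $\varphi_tv\notin\mathcal N$ for almost every $t$.

Fix such a point $x$. For almost every pair $(u,v)$ with $\angle(u,v)<\theta(r_0)$, Proposition~\ref{prop:product} gives
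\[\Psi_v(t)=\psi(\dot c(t+a_+)),\qquad\Psi_u(t)=\psi(\dot c(t+a_-))\]
for almost every $t$. Therefore
\begin{equation}\label{eq:shift}
\Psi_u(t)=\Psi_v\big(t+\Delta(u,v)\big)\qquad\text{for almost every }t.
\end{equation}
Exchanging $u$ and $v$, we see that $\Delta(u,v)+\Delta(v,u)$ is a period of $\Psi_u$. By \eqref{eq:Delta}, for almost every $u$ the function $\Psi_u$ has arbitrarily small positive periods. It is thus almost everywhere equal to a constant $\bar\psi(u)$. Equation \eqref{eq:shift} now says that $\bar\psi(u)=\bar\psi(v)$ for almost all pairs at angle less than $\theta(r_0)$. Since $d\geq2$, the sphere $S_x$ is connected, and $\bar\psi$ is almost everywhere equal on it to a constant $H(x)$.

The function $\bar\psi$ is invariant under the flow, and by Fubini's theorem it equals $\psi$ almost everywhere. It follows that $H(\gamma_v(t))=H(\gamma_v(0))$ for almost every $(v,t)$. Any two points of $M$ are joined by a geodesic, so polar coordinates give $H(x)=H(y)$ for almost every pair $(x,y)$. Hence $\psi$ is constant.
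\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Finiteness and invariance of $m$, and completeness almost everywhere, were established in Section~\ref{sec:unfolding}. By Lemma~\ref{lem:weak} and Proposition~\ref{prop:constant}, every weak limit point of $f\circ\varphi_t$ is a constant, which must be the mean of $f$. This is mixing. Taking $e=0$ and $e=1$ proves (1) and (2).

Let $n=0$. The connectedness of the types is the phenomenon behind Sepp\"al\"a's connectedness theorem for stable real curves \cite{Sep91}, and it can be seen as follows. If $\alpha$ is a circle of fixed points of $\sigma$, then $D_\alpha\sigma$ is represented by an involution which rotates $\alpha$ by a half-turn, has no fixed point near $\alpha$, and agrees with $\sigma$ elsewhere. This move removes one fixed circle. Every type is thus connected to the unique type without fixed points. The assertion about proportions of time follows from the ergodic theorem.
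\end{proof}

\subsection{Finite length of typical geodesics}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We first check that a real curve exists. If $S/\sigma$ is non-orientable, take the preimage of a 1-sided simple closed curve. The involution exchanges its two sides, so it could bound a disc with at most one puncture only if $S$ were a sphere with at most two punctures. If $S/\sigma$ is orientable, it has boundary. If it is not a disc once the punctures are filled in, take the double of a non-separating arc. If it is a disc, then $g=0$ and $n\geq5$, and we take the double of an arc cutting off one interior puncture or two consecutive boundary punctures.

Let $\alpha$ be a real curve and let $q\in\T(\{\alpha\})$. The midpoint of $q$ and $\sigma q$ lies in $\Tb_\sigma\cap\T(\{\alpha\})$, so the wall of $\alpha$ is not empty. By Proposition~\ref{prop:C2}, a set of vectors of positive measure reaches this wall within unit time.

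Take $e=0$. By Theorem~\ref{thm:mixing} the reflected flow is ergodic, so almost every trajectory meets a wall both in the future and in the past. As shown in Section~\ref{sec:unfolding}, almost every trajectory avoids $\Sigma$ and the intersections of walls, and crosses walls transversally. The part of the trajectory between two consecutive walls is a maximal geodesic of $\T_\sigma$. This proves the first two assertions.

The last assertion is Santal\'o's formula for this billiard. Let $\nu$ be the inward unit normal of $\partial\M_\sigma$. For an inward unit vector $w$ on a wall, let $L(w)$ be the length of the geodesic it enters. By what we have just proved, the map $(w,t)\mapsto\varphi_tw$, $0<t<L(w)$, parametrises almost all of $\PP$. It pulls $m$ back to $\langle w,\nu\rangle\,dw\,dt$. Hence
\[\int L(w)\,\langle w,\nu\rangle\,dw=d\,\omega_d\vol(\M_\sigma),\qquad\int\langle w,\nu\rangle\,dw=\omega_{d-1}\area(\partial\M_\sigma).\]
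Both quantities are positive, and finite by Lemma~\ref{lem:bounds}. Their ratio is \eqref{eq:mean}.
\end{proof}

\appendix

\section{Derivative estimates at the walls}\label{sec:appendix}

We keep the notation of Lemma~\ref{lem:box} and of the proof of Proposition~\ref{prop:C2}, and work in a single chamber. The box will be shrunk a finite number of times without further mention. We write $\partial_\alpha=\partial/\partial\rho_\alpha$.

\begin{lemma}\label{lem:derivatives}
The derivatives of order at most two of $G^{ab}$, in the coordinates $(\rho,x)$, extend continuously to $[0,r)^k\times V$. Those involving $\partial_\alpha$ vanish on $\{\rho_\alpha=0\}$.
\end{lemma}

\begin{proof}
Put $u_\alpha=\log\rho_\alpha$. We write $F=O_\infty(\chi)$ if $F$ and each of its derivatives in the coordinates $(u,x)$ is $O(\chi)$. Let $\chi$ be a product of positive powers of some of the $\rho_\alpha$. It varies by a bounded factor on cubes of fixed size in $(u,x)$. The Landau--Kolmogorov interpolation inequality on these cubes gives
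\begin{equation}\label{eq:interp}
F=O_\infty(1)\ \text{ and }\ F=O(\chi)\quad\Longrightarrow\quad F=O_\infty(\chi^{1-\eta})\ \text{ for every }\eta>0.
\end{equation}

\emph{Step 1: logarithmic derivatives are bounded.} By \eqref{eq:G}, the Weil--Petersson metric is comparable to $\sum d\rho_\alpha^2+\sum dx_i^2$. Choose $\epsilon$ in (M1) so that the curves shorter than $\epsilon$ on the box are exactly those of $\tau$. By (M1) and \eqref{eq:notwist}, the Teichm\"uller norm on $\T_\sigma$ is then comparable to the Euclidean norm of $(du,dx)$.

In the Bers embedding centred at $q\in\T_\sigma$, the involution $\sigma$ acts antilinearly, so $\T_\sigma$ is an open subset of a real linear subspace. By (M2), the map from this subspace to the coordinates $(u,x)$ has bounded derivatives of every positive order at the origin. By the previous paragraph, its differential there has a bounded inverse. These bounds are uniform in $q$. Applying (M2) again, the coefficients of the metric in the coordinates $(u,x)$ are $O_\infty(1)$.

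If $(G_{ab})$ is the inverse of $(G^{ab})$, these coefficients are $\rho_\alpha\rho_{\alpha'}G_{\alpha\alpha'}$, $\rho_\alpha G_{\alpha i}$ and $G_{ij}$. Inverting \eqref{eq:G} gives
\[G_{\alpha\alpha'}-\delta_{\alpha\alpha'}=O(\rho_\alpha^3\rho_{\alpha'}^3),\qquad G_{\alpha i}=O(\rho_\alpha^3).\]
Apply \eqref{eq:interp} to $\rho_\alpha\rho_{\alpha'}(G_{\alpha\alpha'}-\delta_{\alpha\alpha'})$ and to $\rho_\alpha G_{\alpha i}$. This shows that $G_{ab}=O_\infty(1)$ for all $a,b$, and hence that $G^{ab}=O_\infty(1)$. Another application of \eqref{eq:interp} gives
\begin{equation}\label{eq:offdiag}
G^{\alpha b}-\delta^{\alpha b}=O_\infty(\rho_\alpha^{11/4}).
\end{equation}

\emph{Step 2: normal derivatives are small.} Let $X^a=\sum_cG^{ac}\partial_c$ be the gradients of the coordinates. The symmetry of Hessians gives
\[X^\alpha G^{ab}=X^aG^{\alpha b}+X^bG^{\alpha a}-2\Hess\rho_\alpha(X^a,X^b).\]
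The last term is $O(\rho_\alpha^3)$ by (W2) and \eqref{eq:notwist}. Put $\rho_*=\min_\alpha\rho_\alpha$ and $F=G^{ab}$. By \eqref{eq:offdiag}, the right-hand side is $O(\rho_\alpha^{11/4}/\rho_*)$, while the left-hand side is $\partial_\alpha F+O(\rho_\alpha^3/\rho_*)$. Therefore
\begin{equation}\label{eq:normal}
\partial_\alpha F=O(\rho_\alpha^{11/4}/\rho_*).
\end{equation}

To remove the denominator, consider the path $t\mapsto(\max(\rho,t),x)$ for $0\leq t\leq s$, where the maximum is taken in each coordinate. Only the smallest coordinates move along it, and they are equal to $t$. By \eqref{eq:normal},
\[F(\rho,x)-F(\max(\rho,s),x)=O(s^{11/4}).\]
The second term does not depend on $\rho_\alpha$ as long as $\rho_\alpha\leq s$. Thus $F$ changes by $O(s^{11/4})$ when $\rho_\alpha$ varies in $(0,s]$ and the other coordinates are fixed. On each cube of fixed size in $(u,x)$, apply the interpolation inequality to the difference between $F$ and its value on a slice $\{u_\alpha=\text{const}\}$ of the cube. We obtain
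\begin{equation}\label{eq:final}
\rho_\alpha\partial_\alpha F=O_\infty(\rho_\alpha^{5/2})\qquad\text{for every }\alpha\in\tau.
\end{equation}

\emph{Step 3: extension to the faces.} By Step 1 and \eqref{eq:final}, $F$ and each of its derivatives in $(u,x)$ is Lipschitz in $(\rho,x)$, and so extends continuously to the faces. This deals with the derivatives in $x$ alone. It also deals with any other derivative away from the faces $\{\rho_\alpha=0\}$ for which $\partial_\alpha$ occurs in it. Near those faces, \eqref{eq:final} gives
\[\partial_\alpha F,\ \partial_i\partial_\alpha F=O(\rho_\alpha^{3/2}),\qquad\partial_\alpha\partial_{\alpha'}F=O\big(\min(\rho_\alpha,\rho_{\alpha'})^{1/2}\big),\]
including the case $\alpha=\alpha'$. These derivatives therefore extend continuously by zero.
\end{proof}

\end{document}
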